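\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}

\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Corollary}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{On the Limits of Equilibrium of Rotating and Tidally Strained Stars of Arbitrary Shape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how much rotation, and how strong a tide, a self-gravitating fluid in equilibrium can bear. We prove that, among all densities with a given upper bound and given horizontal and vertical gravitational energies, the homogeneous spheroid has the least moment of inertia. It follows that the Maclaurin sequence is the exact upper boundary of the set of all rotating stars, in the diagram of mean angular velocity against the ratio of kinetic to gravitational energy. Nothing is assumed about the shape, the symmetry, the equation of state or the law of rotation. We also prove that the tidal limits of Roche and Jeans, which were computed for ellipsoids, hold for homogeneous liquid bodies of arbitrary shape. In all these statements the extremal bodies are shown to be ellipsoids.
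\end{abstract}

\section{Introduction}

A self-gravitating perfect fluid obeys the Euler-Poisson equations
\begin{subequations}\label{EP}
\begin{align}
&\partial_t\rho+\nabla\cdot(\rho v)=0,\\
&\partial_t(\rho v)+\nabla\cdot(\rho v\otimes v)+\nabla P=-\rho\nabla\Phi,\label{EPb}\\
&\Phi(t,x)=-\mathsf G\int\frac{\rho(t,x')}{|x-x'|}\,dx'.
\end{align}
\end{subequations}
We study bounded masses which rotate steadily about the $x_3$-axis. Put $\varpi=\sqrt{x_1^2+x_2^2}$, and let $\rho_*$ be the maximal density. When the angular velocity $\Omega$ is constant, the rotation is measured by
\begin{equation}\label{beta0}
\beta=\frac{\Omega^2}{2\pi\mathsf G\rho_*}.
\end{equation}
The region occupied by the fluid is unknown. It may be a ball, a ring, or several separate pieces.

\medskip

Gaseous stars with small $\beta$ were constructed by L. Lichtenstein \cite{Li}, and by J. Jang and T. Makino \cite{JM1,JM2} for general equations of state and rotation laws. Rapidly rotating stars were obtained by J. F. G. Auchmuty and R. Beals \cite{AB} by minimization, and by W. A. Strauss and Y. Wu \cite{SW} by global continuation; see the survey \cite{Wu}. Computations \cite{Ja,OM,Ha,AKM} show a great variety of further equilibria. These works do not say where the set of all equilibria ends.

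That question is an old one. H. Poincar\'e \cite{Po} showed in 1885 that $\beta\le1$. U. Crudeli \cite{Cr} obtained $\beta\le1/2$ for convex liquid figures, and W. Nikliborc \cite{Ni} removed the convexity. See \cite{Li,Ta,Iu} for this history and for heterogeneous masses. The bound $1/2$ is the best published one known to us. On the other side, the Maclaurin spheroids reach $\beta=0.2246\ldots$.

For tides the situation is similar. The Roche limit $2.455$, inside which a liquid satellite is said to be torn apart, is the point where a sequence of \emph{ellipsoids} turns back \cite[Chapter 8]{Ch}. Its derivation does not exclude a satellite of some other shape.

The purpose of this article is to show that the ellipsoids do mark the boundary. For rotation we find the whole boundary curve (Theorem \ref{Th2}): a star of any shape, with any equation of state and any rotation law, turns no faster on average than the Maclaurin spheroid which has the same maximal density and the same ratio of kinetic to gravitational energy. This is deduced from a sharp inequality which holds for arbitrary densities, in equilibrium or not (Theorem \ref{Th1}). For tides we show that a liquid body of any shape can be in equilibrium only if an ellipsoid can (Theorem \ref{Th3}). The tidal result is proved for homogeneous liquids only.

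The difficulty is that the virial theorem leads to the kernel $(\varpi^2-2x_3^2)/|x|^3$. Both this kernel and its Fourier transform change sign. Hence neither rearrangement nor the convexity which underlies the ellipse law of \cite{CM} applies. We cut the body by planes, prove a sharp inequality in each plane, and then find a \emph{positive} weight on the set of planes which rebuilds the kernel exactly.

Several ingredients are borrowed. The tensor virial identities are used as in S. Chandrasekhar \cite{Ch}. The symmetrization of the Cauchy kernel is familiar from M. S. Melnikov \cite{Me}. Averaging one-dimensional inequalities over directions is the device of E. B. Davies \cite{Da}; for slicing in the torsion problem see also \cite{BF}. The isotropic case of \eqref{F1} below is an $L^2$ inequality of Ahlfors-Beurling type, cf. \cite{WZ}, and \eqref{DW} is the argument of J. B. Diaz and A. Weinstein \cite{DW}.

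The article is organized as follows. Section 2 fixes the notions of equilibrium and introduces the chord function. Section 3 states the results and derives the bound on rotation from Theorem \ref{Th1}. The planar inequality is proved in Section 4, and it is averaged in Section 5 to give Theorem \ref{Th1}. Section 6 treats the tidal problem. Section 7 comments on time-dependent flows and on what remains open.

\section{Notations and problem setting}

By a \emph{density} we mean a bounded Borel function $\rho\ge0$ with compact support. In $\mathbb R^3$ we suppose that it does not vanish almost everywhere, and we put
\begin{align}
&W_i=\frac{\mathsf G}{2}\iint\rho(x)\rho(x')\frac{(x_i-x_i')^2}{|x-x'|^3}\,dx\,dx',
&&W=W_1+W_2+W_3,\\
&I_i=\int\rho\,x_i^2\,dx,&&I=I_1+I_2.
\end{align}
Thus $-W$ is the gravitational energy, and $I$ is the moment of inertia about the $x_3$-axis. The field $\nabla\Phi$ is bounded and continuous, and symmetrization in $x,x'$ gives
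\begin{equation}\label{xgrad}
\int\rho\,x_i\,\partial_i\Phi\,dx=W_i .
\end{equation}

\begin{Definition}
A rotating figure consists of a density $\rho$, an integrable function $P$ with compact support, and a bounded measurable function $\Omega$, such that
\begin{equation}\label{R}
\nabla P=-\rho\nabla\Phi+\rho\,\Omega^2\,(x_1,x_2,0)
\end{equation}
in the sense of distributions on $\mathbb R^3$.
\end{Definition}

This covers the stationary axisymmetric solutions of \eqref{EP} with velocity $v=\Omega\,(-x_2,x_1,0)$, barotropic or not. It also covers all bodies, axisymmetric or not, which are at rest in a frame turning with a constant $\Omega$. For a rotating figure we put
\begin{equation}
T=\frac12\int\rho\,\Omega^2\varpi^2dx,\qquad
\beta=\frac{1}{2\pi\mathsf G\rho_*}\cdot\frac{2T}{I},\qquad \rho_*=\|\rho\|_{L^\infty}.
\end{equation}
Here $2T/I$ is the mean of $\Omega^2$ with respect to $\rho\varpi^2dx$, so that $\beta$ agrees with \eqref{beta0} for uniform rotation. We test \eqref{R} with the divergence-free field $(x_1,x_2,-2x_3)$. The pressure drops out, and \eqref{xgrad} gives
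\begin{equation}\label{virial}
2T=W-3W_3 .
\end{equation}

Every homogeneous oblate spheroid is a rotating figure with a constant $\Omega$. These are the Maclaurin spheroids \cite[Chapter 5]{Ch}. For the eccentricity $e\in\,]0,1[$ they have $\beta=\beta_{\mathsf M}(e)$ and $T/W=\tau_{\mathsf M}(e)$, where
\begin{align}
\beta_{\mathsf M}(e)&=\frac{(3-2e^2)\sqrt{1-e^2}}{e^3}\arcsin e-\frac{3(1-e^2)}{e^2},\\
\tau_{\mathsf M}(e)&=\frac{3}{2e^2}\Big(1-\frac{e\sqrt{1-e^2}}{\arcsin e}\Big)-1 .
\end{align}
The function $\tau_{\mathsf M}$ increases from $0$ to $1/2$. The function $\beta_{\mathsf M}$ rises from $0$ to its maximum
$$\beta_*=0.22466\ldots\qquad\mbox{at}\qquad e_*=0.9299\ldots,$$
and then decreases to $0$.

\begin{Definition}
Let $\lambda=(\lambda_1,\lambda_2,\lambda_3)\in\mathbb R^3$. A tidal figure for $\lambda$ is a bounded Borel set $D$ of positive measure with the following property. For $\rho=\rho_*1_D$ there is an integrable function $P$, vanishing outside $D$, such that
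\begin{equation}\label{Td}
\nabla P=-\rho\nabla\Phi+4\pi\mathsf G\rho_*\,\rho\,(\lambda_1x_1,\lambda_2x_2,\lambda_3x_3)
\end{equation}
in the sense of distributions on $\mathbb R^3$.
\end{Definition}

Let a mass $M'$ lie at a large distance $d$, and put $\mu=M'/(4\pi\rho_*d^3)$. Roche's problem, that of a small synchronous satellite on a circular orbit, is the case $\lambda=\mu(3,0,-1)$. Jeans's problem, without rotation, is the case $\lambda=\mu(2,-1,-1)$. No regularity or connectedness of $D$ is required. Sets and densities are identified when they agree almost everywhere.

\medskip

In the lemmas and their proofs we choose units such that
$$\rho_*=1,\qquad 4\pi\mathsf G=1 .$$
Let $0\le\rho\le1$ be a density on $\mathbb R^n$, where $n=2$ or $3$. For a unit vector $\theta$ we define
\begin{align}
h_\theta(x)&=\frac12\int_{\mathbb R}\mathrm{sgn}(r)\,\rho(x-r\theta)\,dr,\\
L(\theta)&=\int_{\mathbb R^n}\int_0^\infty\rho(x)\rho(x+r\theta)\,r\,dr\,dx .
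\end{align}
Then $\theta\cdot\nabla h_\theta=\rho$. If $\rho$ is the indicator of a convex set, $h_\theta(x)$ is the signed distance of an interior point $x$ from the midpoint of the chord through $x$ parallel to $\theta$. We write $\langle\,\cdot\,\rangle$ for the mean over $\theta\in S^2$. For $n=3$, polar coordinates give
\begin{equation}\label{WL}
W_i=\frac12\big\langle\theta_i^2L(\theta)\big\rangle,\qquad
\nabla\Phi(x)=\big\langle\theta\,h_\theta(x)\big\rangle .
\end{equation}

\begin{Lemma}\label{L1}
For every $\theta$ we have
\begin{equation}\label{chord}
\int\rho\,h_\theta^2\,dx\le\frac12L(\theta).
\end{equation}
If equality holds for almost every $\theta$, then $\rho$ is the indicator of an open convex set, possibly empty. Conversely, such an indicator gives equality for every $\theta$.
\end{Lemma}

Proof. Consider one line parallel to $\theta$, with arc length $r$. Put $m(r)=\int_{-\infty}^r\rho$ and $M=m(+\infty)$. On this line $h_\theta=m-M/2$, so the line contributes $M^3/12$ to the left side. Its contribution to $L(\theta)$ is
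$$\iint_{r_1<r_2}(r_2-r_1)\rho(r_1)\rho(r_2)\,dr_1dr_2=\int m(M-m)\,dr\ge\int m(M-m)\rho\,dr=\frac{M^3}{6}.$$
This proves \eqref{chord}. Equality holds on the line if and only if $\rho=1$ almost everywhere on $\{0<m<M\}$, that is, if and only if $\rho$ is there the indicator of an interval. The convexity follows from Proposition \ref{PA} in the Appendix. $\square$

\medskip

Let $Q(x)=\sum q_kx_k^2$ with $q_k>0$, and let $\rho$ be the indicator of $\{Q<1\}$. Inside this set
\begin{equation}\label{hell}
h_\theta(x)=\frac{\sum q_k\theta_kx_k}{Q(\theta)} .
\end{equation}
A linear change of variables shows that $L(\theta)$ is a constant multiple of $1/Q(\theta)$. For $n=3$, \eqref{WL} gives the classical formula
\begin{equation}\label{Ai}
\partial_i\Phi=A_i(q)\,x_i\quad\mbox{in }\{Q<1\},\qquad
A_i(q):=\Big\langle\frac{q_i\theta_i^2}{Q(\theta)}\Big\rangle,\qquad\sum_iA_i=1 .
\end{equation}
For $a>0$ and $\epsilon>-1$ we denote the spheroids by
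$$E(a,\epsilon)=\{x\in\mathbb R^3\ |\ \varpi^2+(1+\epsilon)x_3^2<a^2\}.$$

\begin{Lemma}\label{L2}
For every density on $\mathbb R^3$ there is exactly one pair $(a,\epsilon)$ such that the indicator of $E(a,\epsilon)$ has the same $W$ and the same $W_3$. We have $\epsilon>0$ if and only if $3W_3<W$.
\end{Lemma}

Proof. For any density $0<W_3/W<1$. For $E(a,\epsilon)$,
$$\frac{W_3}{W}=\int_0^1\frac{\zeta^2\,d\zeta}{1+\epsilon\zeta^2}\Big/\int_0^1\frac{d\zeta}{1+\epsilon\zeta^2}.$$
If $\epsilon'>\epsilon$, the quotient $(1+\epsilon\zeta^2)/(1+\epsilon'\zeta^2)$ decreases in $\zeta$. Hence the right side is strictly decreasing in $\epsilon$. It tends to $1$ as $\epsilon\to-1$, equals $1/3$ at $\epsilon=0$, and tends to $0$ as $\epsilon\to\infty$. This determines $\epsilon$. Since $W$ is proportional to $a^5$, the size is then determined too. $\square$

\section{Results}

Our basic result involves no equation of motion.

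\begin{Theorem}\label{Th1}
Let $\rho$ be a density on $\mathbb R^3$ with $\rho\le\rho_*$. Let $E=E(a,\epsilon)$ be the spheroid for which $\rho_*1_E$ has the same $W$ and $W_3$ as $\rho$. Then
\begin{equation}
I(\rho)\ge I(\rho_*1_E).
\end{equation}
Equality holds if and only if $\rho$ is a translate of $\rho_*1_E$ along the $x_3$-axis.
\end{Theorem}

The proof occupies Sections 4 and 5. For rotating stars we obtain

\begin{Theorem}\label{Th2}
Let $(\rho,P,\Omega)$ be a rotating figure with $T>0$. Then $T/W<1/2$. If $e\in\,]0,1[$ is defined by $\tau_{\mathsf M}(e)=T/W$, then
\begin{equation}\label{main}
\beta\le\beta_{\mathsf M}(e).
\end{equation}
Equality holds if and only if the figure is a Maclaurin spheroid.
\end{Theorem}

Proof. By \eqref{virial} we have $0<3W_3<W$ and $T/W<1/2$. By Lemma \ref{L2} the spheroid $E$ of Theorem \ref{Th1} is oblate, so $\rho_*1_E$ is a Maclaurin spheroid. Applying \eqref{virial} to it, we see that its kinetic energy is also $T$. Hence its eccentricity is $e$, and
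$$2\pi\mathsf G\rho_*\,\beta=\frac{2T}{I(\rho)}\le\frac{2T}{I(\rho_*1_E)}=2\pi\mathsf G\rho_*\,\beta_{\mathsf M}(e).$$
In case of equality $\rho$ is a translate of $\rho_*1_E$. The third component of \eqref{R} then determines $P$, and the other two determine $\Omega^2$ on the star. So the figure is the Maclaurin spheroid. $\square$

\begin{Corollary}\label{C1}
A rotating figure with a given $\beta>0$ exists if and only if $\beta\le\beta_*$. For $\beta=\beta_*$ the only one, up to size and vertical translation, is the Maclaurin spheroid of eccentricity $e_*$. For $\beta<\beta_*$ the ratio $T/W$ of every figure lies between the ratios of the two Maclaurin spheroids with this $\beta$.
\end{Corollary}

For tides we have

\begin{Theorem}\label{Th3}
Let $\lambda_1>0$, $\lambda_2\le0$, $\lambda_3\le0$, and suppose that there is a tidal figure $D$ for $\lambda$. Then some ellipsoid $\{\sum q_kx_k^2<1\}$ is a tidal figure for the same $\lambda$. If $D$ is not an ellipsoid, such an ellipsoidal figure exists also for $s\lambda$, for all $s$ sufficiently near $1$.
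\end{Theorem}

The proof is given in Section 6. The following consequence is immediate.

\begin{Corollary}\label{C2}
Fix $\lambda$ as in Theorem \ref{Th3}. Let $s_*$ be the supremum of those $s>0$ for which some ellipsoid $\{\sum q_kx_k^2<1\}$ is a tidal figure for $s\lambda$. Then there is no tidal figure at all for $s\lambda$ with $s>s_*$, and every tidal figure for $s_*\lambda$ is an ellipsoid.
\end{Corollary}

{\bf Applications:}

\medskip

\textbullet\ For a monotone uniformly rotating polytrope, $\beta$ is the parameter of the distorted Lane-Emden function $\Theta(r,\zeta;\nu,\beta)$ of \cite{JM1,JM2}. Whatever the index $\nu$, no continuation of these functions reaches $\beta=\beta_*$. The same bound holds for white dwarfs, for rings, and for synchronous binary and multiple stars.

\medskip

\textbullet\ The estimate \eqref{main} holds for the differentially rotating stars of \cite{AB,JM2,SW}, whether the angular velocity or the angular momentum per unit mass is prescribed. Their total angular momentum $J=\int\rho\,\Omega\varpi^2dx$ satisfies $J^2\le2TI$. Hence
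$$J^2\le2\pi\mathsf G\rho_*\,\beta_{\mathsf M}(e)\,I^2 .$$

\textbullet\ The Roche ellipsoids end at $\mathsf GM'/d^3\approx0.0901\,\pi\mathsf G\rho_*$ \cite[Chapter 8]{Ch}. Let the planet have radius $R'$ and mean density $\rho'$. By Corollary \ref{C2}, in Roche's problem no bounded liquid satellite of any shape, and no bounded group of such bodies of density $\rho_*$, is in equilibrium when $d$ is below the classical value
$$d_*\approx2.455\,(\rho'/\rho_*)^{1/3}R' .$$
In Jeans's problem the corresponding limit is $\mathsf GM'/d^3\approx0.1255\,\pi\mathsf G\rho_*$.

\medskip

The decimal values above are quoted from \cite{Ch}. None of them enters a proof.

\section{An inequality in the plane}

In this section $0\le\rho\le1$ is a density on $\mathbb R^2$, with coordinates $y=(y_1,y_2)$.

\begin{Proposition}\label{P1}
For every $\sigma>0$,
\begin{equation}\label{plane}
\int_{S^1}\big[(1+\sigma)^2\theta_1^2-1\big]L(\theta)\,d\theta\le4\pi\sigma^2\int\rho\,y_1^2\,dy .
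\end{equation}
Equality holds if and only if $\rho=0$ or $\rho$ is the indicator of an ellipse of the form
\begin{equation}\label{ellipse}
\sigma^2y_1^2+(y_2-c)^2<b^2 .
\end{equation}
\end{Proposition}

The point is that $y_2$ does not appear on the right of \eqref{plane}.

\medskip

Proof. We write $\|f\|^2=\int\rho f^2dy$ and put
\begin{align*}
F(y)&=\int\frac{y-y'}{|y-y'|^2}\,\rho(y')\,dy'=\int_{S^1}\theta\,h_\theta(y)\,d\theta,\\
V_i&=\frac12\iint\rho(y)\rho(y')\frac{(y_i-y_i')^2}{|y-y'|^2}\,dy\,dy'=\frac12\int_{S^1}\theta_i^2L(\theta)\,d\theta .
\end{align*}
The field $F$ is bounded and continuous, and $\int\rho\,y_1F_1\,dy=V_1$.

\medskip

{\it Step 1.} We claim that
\begin{equation}\label{iso}
\|F_1\|=\|F_2\| .
\end{equation}
With $z=y_1+iy_2$, the function $F_1-iF_2$ is the Cauchy transform of $\rho$. Therefore
$$\int\rho\,(F_1-iF_2)^2dy=\iiint\frac{\rho(z)\rho(z')\rho(z'')}{(z-z')(z-z'')},$$
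and this integral converges absolutely. For distinct $z,z',z''$,
$$\frac1{(z-z')(z-z'')}+\frac1{(z'-z'')(z'-z)}+\frac1{(z''-z)(z''-z')}=0 .$$
The three terms have the same integral, which must therefore vanish. Its real part gives \eqref{iso}.

\medskip

{\it Step 2.} Let $Q(\theta)=\sigma^2\theta_1^2+\theta_2^2$. The functions $\theta_1/Q$ and $\theta_2/Q$ are orthogonal in $L^2(S^1,Q\,d\theta)$. Their squared norms are
$$N_1=\int_{S^1}\frac{\theta_1^2}{Q}\,d\theta=\frac{2\pi}{\sigma(1+\sigma)},\qquad
N_2=\int_{S^1}\frac{\theta_2^2}{Q}\,d\theta=\frac{2\pi}{1+\sigma}.$$
Their inner products with $\theta\mapsto h_\theta(y)$ are $F_1(y)$ and $F_2(y)$. So Bessel's inequality reads
\begin{equation}\label{Bessel}
\frac{F_1(y)^2}{N_1}+\frac{F_2(y)^2}{N_2}\le\int_{S^1}Q(\theta)\,h_\theta(y)^2\,d\theta .
\end{equation}
We integrate against $\rho\,dy$, and use \eqref{iso} on the left and Lemma \ref{L1} on the right. This gives
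\begin{equation}\label{F1}
\frac{(1+\sigma)^2}{2\pi}\,\|F_1\|^2\le\sigma^2V_1+V_2 .
\end{equation}

{\it Step 3.} By \eqref{F1},
\begin{align}
0&\le\frac{(1+\sigma)^2}{2\pi}\Big\|F_1-\frac{2\pi\sigma}{1+\sigma}\,y_1\Big\|^2\label{square}\\
&\le\sigma^2V_1+V_2-2\sigma(1+\sigma)V_1+2\pi\sigma^2\|y_1\|^2 .\nonumber
\end{align}
That is, $(1+\sigma)^2V_1-(V_1+V_2)\le2\pi\sigma^2\|y_1\|^2$, which is \eqref{plane}.

\medskip

{\it Step 4.} For the ellipse \eqref{ellipse}, formula \eqref{hell} gives
\begin{equation}\label{hQ}
h_\theta(y)=\frac{\sigma^2\theta_1y_1+\theta_2(y_2-c)}{Q(\theta)} .
\end{equation}
Hence \eqref{Bessel} and \eqref{chord} are equalities, and $F_1=N_1\sigma^2y_1$ makes the square in \eqref{square} vanish. So \eqref{plane} is an equality.

Conversely, suppose that equality holds and $\rho\ne0$. Then \eqref{chord} is an equality for almost every $\theta$, so $\rho=1_D$ with $D$ open and convex. Equality in \eqref{Bessel} and \eqref{square} gives
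$$h_\theta(y)=\frac{\sigma^2\theta_1y_1+\theta_2F_2(y)/N_2}{Q(\theta)}$$
almost everywhere on $D\times S^1$, and then everywhere by continuity. Taking $\theta=(0,1)$, we find $F_2/N_2=y_2-c(y_1)$, where $c(y_1)$ is the height of the midpoint of the vertical chord. Since $h_\theta(y+r\theta)=h_\theta(y)+r$ in $D$, we get $\theta_2\,[c(y_1+r\theta_1)-c(y_1)]=0$. Thus $c$ is constant and \eqref{hQ} holds.

By \eqref{hQ}, the restriction of $\sigma^2y_1^2+(y_2-c)^2$ to any chord of $D$ is stationary at the midpoint. So this function takes equal values at the two ends of the chord. Keeping one end fixed and moving the other, we see that it is locally constant on $\partial D$, hence constant. Therefore $D$ is an ellipse \eqref{ellipse}. $\square$

\section{Averaging over planes}

Fix $\epsilon>-1$. For $0\le\zeta<1$ we put
\begin{equation}
\sigma(\zeta)=\frac1{\sqrt{1+\epsilon(1-\zeta^2)}},\qquad
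k(\zeta)=\frac{(1+\sigma(\zeta))^2}{1-\zeta^2}.
\end{equation}
The number $\sigma(\zeta)$ will be the ratio of the axes of the sections of $E(a,\epsilon)$ by planes whose unit normal has vertical component $\pm\zeta$. We first construct the weight for these planes.

\begin{Lemma}\label{L3}
There are a number $\alpha$ and a continuous function $w>0$ on $]0,1[$, with $w$ and $kw$ bounded, such that for all $0<s<1$
\begin{equation}\label{Abel}
\int_0^s w(\zeta)\big[k(\zeta)(s^2-\zeta^2)-1\big]\frac{d\zeta}{\sqrt{s^2-\zeta^2}}=\frac\pi4\,(\alpha s^2-2).
\end{equation}
\end{Lemma}

Proof. Put
$$\mathcal E(\zeta)=\exp\Big(-\int_0^\zeta\eta\,k(\eta)\,d\eta\Big).$$
This function is positive and decreasing. Since $1\le(1-\zeta^2)k\le C$, we have $\mathcal E\le\sqrt{1-\zeta^2}$, and $k\mathcal E$ is integrable. Define
\begin{equation}\label{w}
\alpha=\frac{\int_0^1k\mathcal E\,d\eta}{\int_0^1\mathcal E\,d\eta}>0,\qquad
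w(\zeta)=\frac{\zeta}{\mathcal E(\zeta)}\int_\zeta^1\mathcal E(\eta)\Big(\alpha+\frac1{\eta^2}\Big)d\eta .
\end{equation}
Clearly $w>0$. As $\mathcal E$ decreases, $w\le(1-\zeta)(1+\alpha\zeta)$. So $w$ and $kw$ are bounded.

An integration by parts gives $\int_\zeta^1\mathcal E\eta^{-2}d\eta=\mathcal E(\zeta)/\zeta-\int_\zeta^1k\mathcal E\,d\eta$. Hence
$$\frac{w(\zeta)-1}{\zeta}=\frac1{\mathcal E(\zeta)}\int_\zeta^1(\alpha-k)\mathcal E\,d\eta .$$
By the choice of $\alpha$, this tends to $0$ as $\zeta\to+0$. Its derivative is $k(w-1)-(\alpha-k)=kw-\alpha$. Therefore the function $K(\zeta)=\int_0^\zeta kw\,d\eta$ satisfies
\begin{equation}\label{Kw}
\zeta K(\zeta)-w(\zeta)=\alpha\zeta^2-1 .
\end{equation}
Integrating by parts once more, we have
$$\int_0^skw\,\sqrt{s^2-\zeta^2}\,d\zeta=\int_0^s\frac{\zeta K}{\sqrt{s^2-\zeta^2}}\,d\zeta .$$
By \eqref{Kw}, the left side of \eqref{Abel} is thus $\int_0^s(\alpha\zeta^2-1)(s^2-\zeta^2)^{-1/2}d\zeta$, which equals $\frac\pi4(\alpha s^2-2)$. $\square$

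\medskip

For example, $\epsilon=0$ gives $\alpha=5$ and $w=1-\zeta^2$.

\begin{Proposition}\label{P2}
Let $\kappa=\int_0^1w\sigma^2d\zeta>0$. Every density $0\le\rho\le1$ on $\mathbb R^3$ satisfies
\begin{equation}\label{space}
\alpha(W-W_3)-2W\le\kappa I .
\end{equation}
Equality holds if and only if $\rho$ is the indicator of a vertical translate of some $E(a,\epsilon)$.
\end{Proposition}

Proof. Let $n\in S^2$ with $\zeta=|n_3|<1$. Let $p$ be a horizontal unit vector orthogonal to $n$, and let $p'=n\times p$. Then $(p_3')^2=1-\zeta^2$. On each plane $x\cdot n=d$ we use the coordinates $y_1=p\cdot x$ and $y_2=p'\cdot x$.

For $\theta\in S^2$ write $s^2=\theta_1^2+\theta_2^2$. If $\theta\perp n$, then $\theta_3=(\theta\cdot p')\,p_3'$, so that
$$(\theta\cdot p)^2=1-\frac{\theta_3^2}{1-\zeta^2}=\frac{s^2-\zeta^2}{1-\zeta^2}.$$
We apply Proposition \ref{P1} with $\sigma=\sigma(\zeta)$ on each of these planes and integrate in $d$. The planar quantities $L(\theta)$ add up to the three-dimensional one. Hence
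\begin{equation}\label{onen}
\int_{\theta\perp n}\big[k(\zeta)(s^2-\zeta^2)-1\big]L(\theta)\,d\theta\le4\pi\sigma(\zeta)^2\int\rho\,(p\cdot x)^2dx ,
\end{equation}
where $d\theta$ is arc length on the great circle.

Now we multiply \eqref{onen} by $w(\zeta)>0$ and integrate over $n\in S^2$. The mean of $(p\cdot x)^2$ over the azimuth of $n$ is $\varpi^2/2$. So the right side gives $8\pi^2\kappa I$.

On the left the integrand is bounded, and
$$\int_{S^2}dn\int_{\theta\perp n}d\theta=\int_{S^2}d\theta\int_{n\perp\theta}dn,$$
because both sides are the rotation-invariant measure of mass $8\pi^2$ on orthonormal pairs. On the circle $n\perp\theta$ we have $n_3=s\cos\chi$, with $\chi$ the arc length. Thus
$$\int_{n\perp\theta}f(|n_3|)\,dn=4\int_0^s\frac{f(\zeta)\,d\zeta}{\sqrt{s^2-\zeta^2}} .$$
By Lemma \ref{L3} and \eqref{WL}, the left side becomes
$$\pi\int_{S^2}(\alpha s^2-2)L(\theta)\,d\theta=8\pi^2\big[\alpha(W_1+W_2)-2W\big].$$
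This proves \eqref{space}.

On the plane $x=dn+y_1p+y_2p'$ we have
$$\varpi^2+(1+\epsilon)x_3^2=d^2+y_1^2+y_2^2+\epsilon\,(dn_3+y_2p_3')^2 .$$
The coefficient of $y_2^2$ is $\sigma(\zeta)^{-2}$. So every nonempty section of $E(a,\epsilon)$ is an ellipse \eqref{ellipse}, and equality holds for $E(a,\epsilon)$. Both sides of \eqref{space} are invariant under vertical translations.

Conversely, suppose that equality holds. Since $w>0$, \eqref{plane} is an equality on almost every plane, and there $\rho$ is zero or the indicator of an ellipse. Hence the three-dimensional inequality \eqref{chord} is an equality for almost every $\theta$, and $\rho=1_D$ with $D$ open and convex. Both sides of \eqref{plane} now depend continuously on the plane, as long as it meets $D$ and is not horizontal. So equality holds on every vertical plane meeting $D$.

Each vertical section is therefore an ellipse \eqref{ellipse} with $\sigma=\sigma(0)=(1+\epsilon)^{-1/2}$. In particular $D$ is invariant under $x\mapsto x-2(p\cdot x)p$ for every horizontal unit vector $p$. Thus $D$ is a convex body of revolution about the $x_3$-axis. Its meridian section is one of these ellipses, so $D$ is a vertical translate of some $E(a,\epsilon)$. $\square$

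\medskip

Proof of Theorem \ref{Th1}. Take $E=E(a,\epsilon)$ from Lemma \ref{L2}, and use Proposition \ref{P2} with this $\epsilon$. The left side of \eqref{space} has the same value for $\rho$ and for $1_E$, and for $1_E$ it equals $\kappa I(1_E)$. Hence $\kappa I(1_E)\le\kappa I(\rho)$. If equality holds, $\rho$ is the indicator of a vertical translate of some $E(a',\epsilon)$, and $a'=a$ because the energies agree. $\square$

\section{The limits of Roche and Jeans}

We turn to Theorem \ref{Th3}. Let $\Delta$ be the set of $q=(q_1,q_2,q_3)$ with $q_k>0$ and $\sum q_k=1$. Put $\Lambda=\lambda_1+\lambda_2+\lambda_3$ and
\begin{equation}
\mathcal F_i(q)=(1-\Lambda)q_i-A_i(q)+\lambda_i .
\end{equation}
Then $\mathcal F_1+\mathcal F_2+\mathcal F_3=0$ on $\Delta$. Suppose that all $\mathcal F_i(q)$ vanish. By \eqref{Ai}, the ellipsoid $\{Q<1\}$ with $Q(x)=\sum q_kx_k^2$ is then a tidal figure, with the pressure $P=\frac12(1-\Lambda)(1-Q)$ inside.

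We first show that a figure of any shape produces a point $q$ at which two of these three equations hold as inequalities.

\begin{Proposition}\label{P3}
Let $\lambda_2,\lambda_3\le0$, and let $D$ be a tidal figure for $\lambda$. Then $\Lambda<1$, and there is a $q\in\Delta$ with
\begin{equation}\label{super}
\mathcal F_2(q)\ge0,\qquad\mathcal F_3(q)\ge0 .
\end{equation}
Both inequalities are strict unless $D$ is an ellipsoid.
\end{Proposition}

Proof. Put $\psi=-\Phi+\frac12\sum\lambda_ix_i^2$. Then $\psi\in C^1$, $-\triangle\psi=1_D-\Lambda$, and \eqref{Td} reads $\nabla P=1_D\nabla\psi$. So $P$ is Lipschitz continuous with compact support. Let
$$\Pi=\int P\,dx,\qquad S_{ij}=\int\partial_iP\,\partial_jP\,dx,\qquad S(\theta)=\sum S_{ij}\theta_i\theta_j .$$
We multiply the $i$-th equation by $x_i$ and integrate. By \eqref{xgrad},
\begin{equation}\label{vir2}
\Pi=W_i-\lambda_iI_i .
\end{equation}
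Taking $i=3$, we see that $\Pi>0$. Thus $P$ is a nonzero function with compact support, and $S$ is positive definite. Since $P$ vanishes outside $D$,
\begin{equation}
\mathrm{tr}\,S=\int\nabla P\cdot\nabla\psi\,dx=\int P\,(1_D-\Lambda)\,dx=(1-\Lambda)\Pi .
\end{equation}
Hence $\Lambda<1$. We define $q\in\Delta$ by $q_i=S_{ii}/\mathrm{tr}\,S$.

Recall that $\theta\cdot\nabla h_\theta=1_D$. Integration by parts along lines gives
$$\Pi=-\int_Dh_\theta\;\theta\cdot\nabla P\,dx .$$
By the Schwarz inequality and Lemma \ref{L1},
\begin{equation}\label{PiL}
\Pi^2\le S(\theta)\int_Dh_\theta^2\,dx\le\frac12S(\theta)L(\theta).
\end{equation}
The mean of $S(\theta)$ over the eight sign changes of the coordinates of $\theta$ is $\sum S_{kk}\theta_k^2$. So \eqref{WL}, \eqref{PiL} and the convexity of $r\mapsto1/r$ give
\begin{equation}\label{Wlow}
W_i\ge\Pi^2\Big\langle\frac{\theta_i^2}{S(\theta)}\Big\rangle
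\ge\Pi^2\Big\langle\frac{\theta_i^2}{\sum S_{kk}\theta_k^2}\Big\rangle
=\frac{\Pi\,A_i(q)}{(1-\Lambda)q_i}.
\end{equation}
In the same way, $\Pi=-\int_Dx_i\,\partial_iP\,dx$ implies
\begin{equation}\label{DW}
I_i\ge\frac{\Pi^2}{S_{ii}}=\frac{\Pi}{(1-\Lambda)q_i}.
\end{equation}
For $i=2,3$ we have $-\lambda_i\ge0$. Inserting \eqref{Wlow} and \eqref{DW} into \eqref{vir2}, we obtain $(1-\Lambda)q_i\ge A_i(q)-\lambda_i$. This is \eqref{super}.

Suppose that $\mathcal F_i(q)=0$ for $i=2$ or for $i=3$. Then both inequalities in \eqref{PiL} are equalities for almost every $\theta$. By Lemma \ref{L1} we may take $D$ open and convex. Equality in the Schwarz inequality means that $\theta\cdot\nabla P=-c(\theta)h_\theta$ in $D$, with a constant $c(\theta)>0$. Hence $(\theta\cdot\nabla)^2P=-c(\theta)$ in $D$ for almost every $\theta$. It follows that the Hessian of $P$ in $D$ is a constant negative definite matrix. As $P=0$ on $\partial D$, the set $D$ is an ellipsoid. $\square$

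\begin{Lemma}\label{L4}
Let $\lambda_1>0$ and $\lambda_2,\lambda_3\le0$. If some $q^0\in\Delta$ satisfies \eqref{super}, then $\mathcal F_1=\mathcal F_2=\mathcal F_3=0$ at some point of $\Delta$.
\end{Lemma}

Proof. Let $\{i,j\}=\{2,3\}$. We first note that both means
\begin{equation}\label{sign}
\Big\langle\frac{\theta_1^2-\theta_i^2}{Q(\theta)}\Big\rangle,\qquad
\Big\langle\frac{\theta_j^2\,(\theta_1^2-\theta_i^2)}{Q(\theta)^2}\Big\rangle
\end{equation}
have the sign of $q_i-q_1$. Indeed, the exchange of $\theta_1$ and $\theta_i$ changes the sign of the numerators and turns $Q$ into $Q+(q_i-q_1)(\theta_1^2-\theta_i^2)$. It suffices to average each integrand with its image under this exchange.

If $q$ satisfies \eqref{super}, then $\mathcal F_1(q)\le0$, and therefore
$$\frac{A_1}{q_1}\ge1-\Lambda+\frac{\lambda_1}{q_1}>1-\Lambda\ge\frac{A_i}{q_i}\qquad(i=2,3).$$
The difference $A_1/q_1-A_i/q_i$ is the first mean in \eqref{sign}. So $q_2>q_1$ and $q_3>q_1$.

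Consequently the set of those $q\in\Delta$ which satisfy \eqref{super} and $q_1\ge q_1^0$ is compact. Choose a point $q$ of this set at which $q_1$ is maximal. Suppose that $\mathcal F_i(q)>0$ for $i=2$ or for $i=3$. Increase $q_1$ and decrease $q_i$ by the same small amount. Then $\mathcal F_i$ stays positive. The derivative of $\mathcal F_j$ in this direction is $q_j$ times the second mean in \eqref{sign}, which is positive. So \eqref{super} persists, contrary to the maximality of $q_1$. Hence $\mathcal F_2(q)=\mathcal F_3(q)=0$, and then $\mathcal F_1(q)=0$. $\square$

\medskip

Proof of Theorem \ref{Th3}. Proposition \ref{P3} and Lemma \ref{L4} give an ellipsoidal figure for $\lambda$. If $D$ is not an ellipsoid, the inequalities \eqref{super} are strict. They then remain true, at the same $q$, when $\lambda$ is replaced by $s\lambda$ with $s$ near $1$, and $s\Lambda<1$ as well. Lemma \ref{L4} applies again. $\square$

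\section{Supplementary Remark}

Theorem \ref{Th1} holds for every density, so it also restricts pulsating and convective stars. As in the proof of Theorem \ref{Th2}, it implies
\begin{equation}\label{all}
W-3W_3\le2\pi\mathsf G\rho_*\beta_*\,I\qquad\mbox{whenever}\quad0\le\rho\le\rho_* ;
\end{equation}
the case $W\le3W_3$ is trivial. Consider a distributional solution of \eqref{EP} for $t>0$. Suppose that $\rho$ and the locally integrable pressure are supported in a fixed ball, that $\rho\le\rho_*$, and that the kinetic energy is bounded. Testing \eqref{EPb} with $X=(x_1,x_2,-2x_3)$ gives
$$\frac{d}{dt}\int\rho\,v\cdot X\,dx=\int\rho\,(v_1^2+v_2^2-2v_3^2)\,dx-(W-3W_3).$$
The integral on the left is bounded in $t$. Hence \eqref{all} yields
$$\limsup_{t\to\infty}\frac1t\int_0^t\!\!\int\rho\,\big(v_1^2+v_2^2-2v_3^2-2\pi\mathsf G\rho_*\beta_*\,\varpi^2\big)\,dx\,dt'\le0 .$$

Two questions are left open. The proof of Proposition \ref{P3} uses that the density is constant on the support of the pressure, and we have not proved Theorem \ref{Th3} for gaseous satellites. Nor do we treat tidal fields with two unequal positive $\lambda_i$, which arise in Roche's problem with a finite mass ratio.

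\vspace{8mm}

{\bf\large Appendix}

\medskip

For completeness we prove the standard fact used in Lemma \ref{L1}.

\begin{Proposition}\label{PA}
Let $D\subset\mathbb R^n$ be bounded and measurable. Suppose that, for almost every $\theta$, almost every line parallel to $\theta$ meets $D$ in an interval, up to a null set of the line. Then $D$ agrees almost everywhere with an open convex set.
\end{Proposition}

Proof. Let $D^1$ be the set of density points of $D$. Let $D^\circ\subset D^1$ be the open set of points having a neighborhood almost all of which lies in $D$. By Fubini's theorem, for almost every $s\in\,]0,1[$ we have $(1-s)x+sy\in D$ for almost all $(x,y)\in D\times D$.

For such an $s$, the convolution $1_{(1-s)D}*1_{sD}$ vanishes almost everywhere outside $D$. It is continuous, and it is positive at $(1-s)x+sy$ whenever $x,y\in D^1$. Therefore
$$(1-s)D^1+sD^1\subset D^\circ .$$
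Taking $x=y$, we see that $D^1=D^\circ$. This open set agrees with $D$ almost everywhere. It is stable under convex combinations for a dense set of $s$, and being open it is convex. $\square$

\end{document}
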